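\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof\,\ }}{\hfill\mbox{\ $\diamondsuit$}\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Paths and Tours of Bounded Curvature\\ in Three Dimensions Are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a point robot which moves among polyhedral obstacles in $\R^3$ along a
smooth path of curvature at most one, and which is allowed to touch the
obstacles. We prove that no algorithm decides whether the robot can go from one
placement to another. This holds even for one fixed workspace with rational
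vertices and one fixed target. The existence of a closed path of bounded
curvature going around an obstacle is undecidable as well.
\end{abstract}

\section{Introduction}
Suppose that a point robot has to fly through a polyhedral workspace, always
moving forward and never turning with a radius smaller than one. We are given
its initial and final positions and directions, and we ask whether the flight is
possible. The length of the path plays no role.

Most of what is known about this question concerns the plane. Dubins
\cite{Dub} described the shortest paths when there are no obstacles. Fortune and
Wilfong \cite{FW} proved that the existence of a path among polygonal obstacles
can be decided in exponential time, and Backer and Kirkpatrick \cite{BK} showed
how to find one in time polynomial in the size of the input and of the simplest
solution. Finding a shortest path is NP-hard \cite{RW98}, and so is deciding
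whether there is a path without self-intersections \cite{KKP}. Polynomial
algorithms exist inside a convex polygon \cite{ABL,ACMV}. Boissonnat,
Czyzowicz, Devillers, Robert and Yvinec \cite{BCDRY} computed in linear time a
convex tour of smallest curvature around an obstacle in such a polygon. They
asked how far exact algorithms extend to more general workspaces, and where the
problem becomes hard.

In three dimensions, Sussmann \cite{Sus} described the shortest paths in empty
space, and Reif and Wang \cite{RW00} gave an approximation algorithm in the
presence of obstacles. To our knowledge, it was not known whether the theorem of
Fortune and Wilfong has a counterpart in space. Undecidability has been proved
for billiards and light rays in three dimensions \cite{Moo,RTY}, where the law
of motion determines the trajectory, and for planning problems whose input may
contain arbitrary semialgebraic constraints \cite{VR}. Our robot steers as it
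pleases, and all its obstacles have flat faces.

In this paper we show that there is no exact algorithm in space. There is a
single workspace with rational vertices, and a single target, for which the set
of rational placements from which the target can be reached is not recursive
(Theorem~\ref{main}). As in \cite{BCDRY}, the workspace is closed, so the path
may touch its boundary. Our workspace is the closure of its interior, but it is
pinched along some segments where obstacles touch, and the proof relies on
these contacts.

The idea is to confine the robot between a floor and a ceiling and to force it
to cross the plane halfway between them vertically, on prescribed lines. Its
position on such a line is a real register. Slits make the robot apply to the
register either an affine map or a map whose graph is an arc of an ellipse. The
counters of a counter machine are the exponents of certain primes in the
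denominator of the register, and the arithmetic of the ellipse tests them.

Several ingredients have precedents. Canny and Reif \cite{CR} stored information
in the position of a path in a slit. Prescribing a tangent by letting an
obstacle touch a wall is the device of \cite[Corollary~3.4]{BCDRY}. Prime
exponents as counters go back to Minsky \cite{Min}. One-dimensional maps with
radicals were used to simulate counter machines in \cite{KPS}, and $p$-adic
norms were applied to one-dimensional reachability in \cite{KP}. Detecting a
wrong zero test afterwards, by means of a conserved sum, is familiar from reset
Petri nets (cf.\ \cite{DFS}).

The last part of the paper extends the result to tours.

\section{Preliminaries}
A {\em workspace} is a finite union of closed three-dimensional convex polytopes
with rational vertices. A {\em path} is a $C^1$ curve, parametrized by arc
length, whose unit tangent $T$ is $1$-Lipschitz. Thus all our paths have average
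curvature at most one. A {\em placement} is a point together with a unit vector.
Two paths of lengths $d_1,d_2$ are {\em $\alpha$-close} if $|d_1-d_2|<\alpha$
and, for all $s\in[0,1]$, their positions and their tangents at the times $sd_1$
and $sd_2$ differ by less than $\alpha$.

We write the points of space as $(w,z)$ with $w\in\mathbb{C}$ and $z\in\R$, and
we put $\langle w,w'\rangle=\operatorname{Re}(\bar ww')$. Everything takes place
in the {\em slab} $|z|\le1$. The {\em mid-plane} $z=0$ is identified with
$\mathbb{C}$. A line is {\em rational} if it contains two rational points.

Let $p,v\in\mathbb{C}$ with $|v|=1$. By a {\em quarter circle} we mean a curve
\[
 s\mapsto\big(p+(1-\cos s)v,\ \pm\sin s\big),\qquad 0\le s\le\pi/2,
\]
run in either direction. An {\em upper hop} climbs from $p$ along a quarter
circle and reaches the ceiling $z=1$ with direction $v$. It then follows a
horizontal unit circle, through an angle in $[0,\pi/2)$, until its direction is
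$v'$, and it descends along a quarter circle to a point $p'$ of the mid-plane.
We call $v$ and $v'$ its {\em headings} at $p$ and $p'$. If $v=v'$, the hop is a
{\em semicircle}. If the hop is a semicircle or turns left, then
\begin{equation}\label{pivot}
 p+(1+i)v=p'-(1-i)v',
\end{equation}
since both sides give the center of the left turn. A {\em lower hop} is the
mirror image of an upper hop in the mid-plane.

Two lemmas will force the robot to move by hops. The first one says that a path
which initially leans away from its heading hits the ceiling.

\begin{lemma}\label{quarter}
Let $H$ be a hop with initial heading $v$, and let $u$ be a horizontal unit
vector with $\langle u,v\rangle>0$. Consider a path in the slab which starts in
the mid-plane and is close enough to $H$. If the horizontal component of $T(0)$
is a nonpositive multiple of $u$, then $T(0)$ is vertical and the path begins
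with a quarter circle.
\end{lemma}

\begin{proof}
Say that $H$ is an upper hop. Put $k=\langle u,v\rangle/2$ and fix
$s_0\in(0,\pi/4)$ with $(1+k/2)\cos2s_0>1$. Let $r(s)$ be the angle between
$T(s)$ and the upward direction, and let $r_0=r(0)$. The function $r$ is
$1$-Lipschitz. As the path is close to $H$, we have $r_0\le s_0$, the horizontal
direction of $T(s_0)$ has scalar product at least $k$ with $u$, and $r$ takes
the value $\pi/2$ for a first time $s_1>s_0$. Since $z'=\cos r$,
\begin{equation}\label{height}
 \int_0^{s_1}(1-r')\cos r\,ds=z(s_1)-1+\sin r_0\le r_0 .
\end{equation}
The integrand is nonnegative, and $r\le2s_0$ on $[0,s_0]$. Hence
\[
 (s_0-r(s_0)+r_0)\cos2s_0\le r_0 .
\]
On the other hand, the angle between $T(0)$ and $T(s_0)$ is at most $s_0$. Using
$k\sin r_0\ge\sin(kr_0/2)$, we get
\[
 \cos s_0\le\cos r_0\cos r(s_0)-k\sin r_0\sin r(s_0)\le\cos\big(r(s_0)+kr_0/2\big),
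\]
so $s_0-r(s_0)\ge kr_0/2$. Therefore $(1+k/2)\,r_0\cos2s_0\le r_0$, which gives
$r_0=0$. Now (\ref{height}) shows that $r'=1$ almost everywhere on $[0,s_1]$.
Thus $T$ follows a meridian at unit speed from the pole to the equator.
\end{proof}

The second lemma concerns the part between the two quarter circles, which could
a priori dip below the ceiling.

\begin{lemma}\label{arc}
Let $(w(s),z(s))$, $0\le s\le d$, be a path with tangent
$T=(e^{i\theta}\cos\varphi,\sin\varphi)$, where $\varphi(0)=0$. Put
$c=w+ie^{i\theta}$. Suppose that a unit vector $\nu$ and a constant $k>4d^2$
satisfy $\langle\nu,e^{i\theta(s)}\rangle\ge k$ for all $s$, and
$\langle\nu,c(d)-c(0)\rangle=0$. Then the path is a horizontal left turn of
radius one, and $c$ is constant.
\end{lemma}

\begin{proof}
We have $|\varphi|\le d<1/2$ and $c'=(\cos\varphi-\theta')e^{i\theta}$. The
curvature bound $\varphi'^2+\theta'^2\cos^2\varphi\le1$ gives
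$\theta'\cos\varphi\le1-\varphi'^2/2$, and hence
$\cos\varphi-\theta'\ge\varphi'^2/2-2\varphi^2$. Since $\varphi(0)=0$, we have
$\int\varphi^2\le d^2\int\varphi'^2$. Thus
\[
 0=\int_0^d\langle\nu,e^{i\theta}\rangle(\cos\varphi-\theta')\,ds
 \ \ge\ \Big(\frac k2-2d^2\Big)\int_0^d\varphi'^2\,ds .
\]
So $\varphi=0$ throughout. The first integrand is then nonnegative, and
$\theta'=1$ almost everywhere.
\end{proof}

We fix the primes $\ell_0=53$, $\ell_1=193$, $\ell_2=269$ and put
$M=\ell_0\ell_1\ell_2$. These primes are congruent to $1$ modulo $4$, so there
is a Gaussian integer $N$ with $|N|^2=2M$. Let $G$ be the multiplicative group
generated by $5$, $29$, $\ell_0$, $\ell_1$ and $\ell_2$.

\section{Simulating a Counter Machine}

\subsection{Three Gadgets}
A {\em gadget} consists of a {\em reference hop}, from $p_0$ to $p_0'$, and of
four horizontal lines. The {\em entry line} $L$ passes through $p_0$ and the
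{\em exit line} $L'$ through $p_0'$. The other two lines, the {\em slits}, cross
the two quarter circles. We describe the slits by their projections $S,S'$ on
the mid-plane and by two numbers $t,t'\in(0,1)$; their distances to the
mid-plane are $\sqrt{t(2-t)}$ and $\sqrt{t'(2-t')}$. The gadget is {\em
rational} if $p_0$, $p_0'$ and its four lines in space are rational.

Consider a path from $p$ to $p'$, near the reference hop, which begins and ends
with quarter circles, with headings $v$ and $v'$. It passes through the four
lines when
\begin{equation}\label{fit}
 p\in L,\qquad p+tv\in S,\qquad p'-t'v'\in S',\qquad p'\in L',
\end{equation}
and we then say that it {\em fits} the gadget. Let $f$ be a homeomorphism
between neighborhoods of $p_0$ in $L$ and of $p_0'$ in $L'$. The gadget {\em
computes} $f$ if the following conditions hold.
\begin{description}
\item[(G1)] For $p\in L$ near $p_0$ there is a fitting hop from $p$ to $f(p)$.
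It depends continuously on $p$, and it is the reference hop for $p=p_0$.
\item[(G2)] Every fitting path close enough to the reference hop has $p'=f(p)$.
\end{description}
The next lemma is our way of proving (G2).

\begin{lemma}\label{rigid}
Let an upper semicircle $H$ satisfy (\ref{fit}). Suppose that, for
$(p,v,v',p')$ near the values of $H$, conditions (\ref{fit}) force both
\[
 c=p+(1+i)v\qquad\mbox{and}\qquad c'=p'-(1-i)v'
\]
to lie on a fixed smooth arc $\Gamma$ which is nowhere parallel to the heading
of $H$. Then every fitting path close enough to $H$ is a hop with $c=c'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{arc} to the part between the two quarter circles. Take $\nu$
normal to $c'-c$, or normal to $\Gamma$ if $c=c'$. As the path tends to $H$, the
length $d$ tends to $0$ and $\nu$ tends to a normal of $\Gamma$. With the proper
sign of $\nu$, the product $\langle\nu,e^{i\theta}\rangle$ therefore stays above
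a positive constant.
\end{proof}

\paragraph{The wire.}
Take a line $L$ and a unit vector $v_0$ neither parallel nor perpendicular to
it. Put $t=t'=2/5$, so that the slits have height $4/5$, and
\[
 S=L+tv_0,\qquad S'=L+(2-t)v_0,\qquad L'=L+2v_0 .
\]
The reference hop is a semicircle with heading $v_0$. Near it, (\ref{fit})
forces $v=v'=v_0$, and Lemma~\ref{rigid} applies with $\Gamma=L+(1+i)v_0$. The
wire computes the translation $p\mapsto p+2v_0$. It is rational if $L$, $p_0$
and $v_0$ are.

\paragraph{The lever.}
Take integers $0<k<m$ and put
\[
 t=\frac{2k^2}{m^2+k^2},\quad t'=\frac{(m-k)^2}{m^2+k^2},\quad
 \eta=t+i(2-t'),\quad \mu=2-t+it' .
\]
Then $t\ne t'$ and $\eta+\mu=2+2i$. The heights of the slits are the rational
numbers $1-t'$ and $1-t$. Let
\[
 L=(1-i)\eta\,\R,\qquad S=(1+i)\R,\qquad S'=(1-i)\R,\qquad L'=(1-i)\mu\,\R .
\]
For a unit vector $v$, the number $\omega(v)=(v-i\bar v)/2$ lies in $(1-i)\R$,
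and
\[
 -\eta\,\omega(v)+tv=\frac{\bar\eta v+i\eta\bar v}2\in S,\qquad
 \mu\,\omega(v)-t'\bar v=\frac{\mu v-i\bar\mu\bar v}2\in S' .
\]
Since $L$ is not parallel to $S$, nor $L'$ to $S'$, conditions (\ref{fit}) are
equivalent to $p=-\eta\,\omega(v)$ and $p'=\mu\,\omega(\bar v')$. They give
\[
 c=\Gamma(v),\qquad c'=\Gamma(\bar v'),\qquad\mbox{where}\quad
 \Gamma(v)=\frac{\mu v+i\eta\bar v}2 .
\]
As $|\mu|^2-|\eta|^2=4(t'-t)\ne0$, the map $\Gamma$ is a bijection from the unit
circle onto an ellipse. Its tangent $(i\mu+\eta)/2$ at $v=1$ is not real. Hence
Lemma~\ref{rigid} applies to the semicircle with $v=v'=1$, and every fitting
path close to it has $v'=\bar v$. Conversely, $v=e^{-i\theta}$ and
$v'=e^{i\theta}$ give a fitting hop for every small $\theta>0$, by
(\ref{pivot}). Its starting point $-\eta(1-i)(\cos\theta+\sin\theta)/2$ sweeps
an open interval of $L$. Any of these hops can serve as the reference hop, and
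we take one with $p_0$ rational. The lever is then rational and computes
\[
 p\mapsto\xi p,\qquad \xi=-\mu/\eta,\qquad
 |\xi|^2=g(m,k):=\frac{5m^2-4mk+k^2}{m^2+4mk+5k^2}.
\]

\paragraph{The ladder.}
Take a unit vector $v_1$, put $t=t'=2/5$ and $\Gamma=(3/5+i)\R$, and let
\[
 L=\R,\qquad S=(4+i)\R,\qquad L'=\Gamma+(1-i)v_1,\qquad S'=L'-tv_1 .
\]
For $v=a+ib$, the first two conditions of (\ref{fit}) give
\begin{equation}\label{lad}
 p=(8b-2a)/5,\qquad c=(a+b)(3/5+i)\in\Gamma .
\end{equation}
By avoiding finitely many directions, we make $v_1$ neither parallel nor
perpendicular to $L$ or $\Gamma$, and we make the derivatives of $p$ and $c$
with respect to $\arg v$ nonzero at $v_1$. For $v'$ near $v_1$, the last two
conditions of (\ref{fit}) force $v'=v_1$ and $c'\in\Gamma$. So Lemma~\ref{rigid}
applies to the semicircle with heading $v_1$. Every $v$ slightly clockwise from
$v_1$ gives a fitting hop, and we take one of these, with $v=v_0$, as the
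reference hop. The ladder computes $p\mapsto c+(1-i)v_1$.

We use the ladder after a rotation by $N/|N|$ about the origin. We choose $v_1$
and $v_0$ so that they are rational after this rotation, which makes the gadget
rational. Put $N'=(3/5+i)N$, and write $p=XN$ and $c=YN'$. Since $|c-p|^2=2$,
the point $(X,Y)$ lies on the ellipse
\[
 \cC:\qquad \Big(X-\frac35Y\Big)^2+Y^2=\frac1M ,
\]
and by (\ref{lad}) the heading $v$ parametrizes $\cC$ bijectively. The reference
hop corresponds to a rational point $(X_0,Y_0)$. Near this point $\cC$ is a
graph over either axis, and it is the graph of the map computed by the ladder.

\medskip
Gadgets can be translated, rotated about a vertical axis, and reflected in a
vertical plane or in the mid-plane. To connect them, we need to compare their
ends. A {\em type} consists of a line direction of rational slope and of one of
the four open quadrants $Q$ bounded by this direction and its perpendicular. An
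end of a gadget has this type if its line has this direction and its heading
lies in $Q$, for an upper hop, or in $-Q$, for a lower hop. The two ends of a
wire have the same type. The {\em inverse} of a gadget is its mirror image in
the mid-plane, run backwards. It computes $f^{-1}$, and its entry and exit types
are exchanged.

\begin{lemma}\label{mult}
For every type and every $\lambda\in G\setminus\{1\}$, there is a sequence of
rational levers whose factors $\xi$ have product $\lambda$, which begins and
ends with the given type, and in which each exit type is the next entry type.
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be the unit vectors along $(1-i)\eta$ and $(1-i)\mu$. Their
arguments lie in $(0,\pi/4)$ and $(-\pi/4,0)$, and the headings of the lever are
close to $1$. So the entry quadrant is spanned by $u,-iu$ and the exit quadrant
by $u',iu'$. The reflection $w\mapsto uu'\bar w$ exchanges these two types. The
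reflected lever has factor $\bar\xi$. Thus a lever followed by the reflected
lever forms a {\em pair}, which returns to the initial type and has factor
$g(m,k)$. The inverse pair has factor $1/g(m,k)$.

Any other type is obtained by an isometry $w\mapsto\zeta w$ or
$w\mapsto\zeta\bar w$, where $\zeta$ has rational slope. These isometries, which
include the above reflection, keep the four lines rational, because $L,S,S',L'$
pass through the origin. We choose the rational point $p_0$ afterwards.

It remains to see that the group generated by the numbers $g(m,k)$ contains $G$.
We have
\[
\renewcommand{\arraystretch}{1.4}\setlength{\arraycolsep}{4pt}
\begin{array}{c|cccccccc}
(m,k)&(2,1)&(3,2)&(5,2)&(7,2)&(9,8)&(10,7)&(11,4)&(13,8)\\ \hline
g(m,k)&\frac{13}{17}&\frac{25}{53}&\frac{89}{85}&\frac{193}{125}&
\frac{181}{689}&\frac{269}{625}&\frac{445}{377}&\frac{493}{905}
\end{array}
\]
and so
\[
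 \frac{g(11,4)\,g(2,1)}{g(5,2)}=\frac{25}{29},\qquad
 g(13,8)\,g(9,8)\,g(2,1)=\frac{29}{265}.
\]
The product of these two numbers is $5/53$. Together with $g(3,2)$ it yields $5$
and $53$, and then $29$, $193$ and $269$ follow.
\end{proof}

We call such a sequence a {\em multiplier} by $\lambda$.

\subsection{The Workspace of a Program}
A {\em program} is a finite directed graph. Its vertices, the {\em states}, are
of a first or a second kind. Each edge carries a relation between the old value
$x$ and the new value $y$ of a real register. There are three sorts of edges.
\begin{description}
\item[(a)] $y=\lambda x+b$ with $\lambda\in G\setminus\{1\}$, between states of
the same kind.
\item[(b)] $\big(29x+A,\ (y+B)/5\big)\in\cC$, from the first kind to the second.
\item[(c)] $\big((y+B')/5,\ 29x+A'\big)\in\cC$, from the second kind to the
first.
\end{description}
The constants $b,A,B,A',B'$ are rational. The {\em offsets} of the program are
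the numbers $b$, $A-X_0$, $5Y_0-B$, $A'-Y_0$ and $5X_0-B'$. Its {\em scheme}
consists of all its data except these constants. A {\em run} is a finite walk in
the graph, together with real values which satisfy the relations of the edges.

A {\em network} is a finite set of gadgets whose reference hops meet only at
common endpoints. The endpoints are called {\em joints}. We require that all the
ends at a joint have the same line and the same type, that the arriving hops lie
on one side of the mid-plane, and that the leaving hops lie on the other side.

Give the states of the first kind the entry type of the ladder, and those of the
second kind its exit type. To an edge (a) we assign a multiplier by $\lambda$.
To an edge (b) we assign a multiplier by $29$, the ladder, and a multiplier by
$5$. For an edge (c) we do the same with the inverse ladder. By
Lemma~\ref{mult}, all consecutive types can be made to agree.

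\begin{lemma}\label{layout}
Every scheme has a network of rational gadgets of the following form. Each state
$q$ is a joint $o_q$, which is left by upper hops. Each edge from $q$ to $q'$ is
a chain of gadgets from $o_q$ to $o_{q'}$, made of translates of its assigned
gadgets, in their order, and of wires. Different chains meet only at states.
\end{lemma}

\begin{proof}
For each state, take a rational point $o_q$ and attach to it one upper wire for
each outgoing edge and one lower wire for each incoming edge. These wires have
the type of $q$ and distinct headings, so they meet only at $o_q$. Place these
stars, the levers and the ladders far from each other. Then connect consecutive
pieces by chains of wires, one chain after the other. Lemma~\ref{route} of the
appendix does this without creating intersections.

We now make the network rational. Replace the heading of each wire by a nearby
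rational unit vector, and reassemble each edge by translations, starting from
$o_q$. All gadgets become rational, but the chain misses $o_{q'}$ by a small
rational vector.

To close this gap we use a pair of levers in the chain. Moving the point $p_0$
of a lever by $\tau\in L$ changes its displacement $p_0'-p_0$ by $(\xi-1)\tau$.
In the position in which the lever was defined, this number is real. For the
reflected lever it therefore has the direction of $uu'$, that is, of
$-i\eta\mu$. This direction is not real, because
$\operatorname{Re}(\eta\mu)=t(2-t)-t'(2-t')\ne0$. Hence two small rational
changes of reference hop close the gap. All these changes can be made
arbitrarily small, so they preserve the types and the disjointness of the hops.
\end{proof}

For a state $q$, let $[q,x]$ be the placement with upward direction at the point
$o_q+xN$ or $o_q+xN'$, according to the kind of $q$. We use the same coordinate,
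measured from the joint, at the ends of the multipliers and ladders. Wires
preserve it.

\begin{lemma}\label{space}
For every scheme there is an $\varepsilon>0$ such that every program with this
scheme and with offsets in $(-\varepsilon,\varepsilon)$ has a workspace $W$ with
the following properties, for all $x,x'\in(-\varepsilon,\varepsilon)$.
\begin{enumerate}
\item If $W$ contains a path of length $d$ from $[q,x]$ to $[q',x']$, then there
is a run from $(q,x)$ to $(q',x')$ with at most $d$ edges.
\item If there is a run from $(q,x)$ to $(q',x')$ with all its values in
$(-\varepsilon,\varepsilon)$, then $W$ contains a path from $[q,x]$ to
$[q',x']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the union of the reference hops of the network. Mark the joints, and
the two points where each reference hop crosses its slits. Surround the marked
points by small disjoint rational cubes, each of which meets $K$ only in the
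quarter circles through its marked point. We choose next a small $\alpha>0$,
then a small $\rho>0$, and finally $\varepsilon$.

\smallskip\noindent{\em The tube.}
Let $U$ be a union of small grid cubes in the slab, which contains all points of
the slab within distance $\rho$ of $K$ and lies within distance $2\rho$ of $K$.
We claim that, for $\rho$ small enough, every path in $U$ of length at least one
has three properties.
\begin{itemize}
\item It meets the mid-plane only near joints, and almost vertically.
\item It meets the mid-plane within every stretch of length $10$.
\item Each {\em piece} between two consecutive meetings is $\alpha$-close to a
reference hop or to its reverse.
\end{itemize}
Indeed, let $\rho$ tend to $0$. By the Arzel\`a--Ascoli theorem, subpaths of
bounded length have a subsequence converging in $C^1$ to a path in $K$. A path
in $K$ meets the mid-plane only at joints and vertically, which gives the first
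property. It cannot turn back, and it changes sides whenever it passes a joint.
So a limit of subpaths staying on one side lies in a single hop, and has length
less than $5$. This gives the second property. By the first property a piece has
length at least one, so a limit of pieces is a whole hop. This gives the third.

\smallskip\noindent{\em The offsets.}
Translate a multiplier by $\lambda$, together with the wires between its levers,
by $\tau N$ or $\tau N'$, parallel to its entry and exit lines. These two lines
do not change, and the multiplier now computes
$x\mapsto\lambda x+(1-\lambda)\tau$. As $\lambda\ne1$, rational translations of
size $O(\varepsilon)$ produce all the required offsets. The chain of an edge (b)
then computes successively $X=29x+A$, a point $(X,Y)$ of $\cC$, and $y=5Y-B$.
The chain of an edge (c) does the same with the coordinates exchanged. We leave
$K$, $U$ and the cubes where they are, but from now on the lines of the gadgets
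are the translated ones.

\smallskip\noindent{\em The workspace.}
In the cube of a slit $S\times\{h\}$, keep only the points of $U$ with
\begin{equation}\label{slit}
 |\langle\nu,w-o\rangle|\le|z-h| .
\end{equation}
Here $o\in S$, and $\nu$ is a rational normal of $S$, so short that every
quarter circle through the slit satisfies (\ref{slit}), strictly for $z\ne h$.

At a joint, call {\em outward} the headings of the leaving hops and the
opposites of the headings of the arriving hops. By the definition of a network,
all outward vectors lie in one open quadrant bounded by the line $L$ of the
joint and its perpendicular. Let this quadrant be spanned by a unit vector $u$
along $L$ and a rational normal $\nu$ of $L$ with $|\nu|<1$. In the cube of the
joint, keep only the points of $U$ with
\begin{equation}\label{wall}
 0\le\langle\nu,w-o\rangle\le|z| ,
\end{equation}
where $o\in L$. This describes a vertical wall touched along $L$ by the edge of
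a wedge. Let $W$ be the closure of the interior of what remains of $U$. It is a
workspace.

\smallskip\noindent{\em From a run to a path.}
By (G1), a run with small values gives a sequence of fitting hops, each close to
its reference hop. They join into a path, since consecutive hops are vertical at
their common point and lie on opposite sides. For small $\varepsilon$ this path
stays within $\rho/2$ of $K$. In the cubes it satisfies (\ref{slit}) and
(\ref{wall}), strictly except at finitely many points. Hence it lies in $W$.

\smallskip\noindent{\em From a path to a run.}
A path of positive length from $[q,x]$ to $[q',x']$ has length at least one. Cut
it into pieces. The first piece is close to a hop leaving $o_q$. Since the path
changes sides at each joint, all pieces follow their reference hops forward.
Thus the path follows a walk in the graph.

Consider the point between two consecutive pieces. By (\ref{wall}) it lies on
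the line $L$ of a joint, and the function $\langle\nu,w(s)-o\rangle$ has a local
minimum there. So the horizontal component of the tangent is a multiple of $u$.
The leaving piece and the reverse of the arriving piece start with opposite
tangents, while their reference headings, being outward, both have positive
scalar product with $u$. Lemma~\ref{quarter} therefore applies to one of them,
and shows that the tangent is vertical. It then applies to the other one too. At
the two ends of the whole path the tangent is vertical by assumption.

Consequently, every piece begins and ends with a quarter circle. These reach the
heights of the slits inside the corresponding cubes, so by (\ref{slit}) the
piece fits its gadget. It is $2\alpha$-close to the translated reference hop,
and (G2) applies. Hence the successive values of the register form a run.
\end{proof}

\subsection{A Program for a Counter Machine}
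A {\em two-counter machine} has finitely many states and two counters $c_1,c_2$
with nonnegative integer values. A transition increments a counter, or
decrements a positive counter, or checks that a counter is zero. The machine
{\em accepts} $n$ if it can go from its initial state $q_0$ with counters
$(n,0)$ to its halting state with counters $(0,0)$. Minsky \cite[Chapter~14]{Min}
proved that there is such a machine whose set of accepted integers is not
recursive. We fix one.

For $x\in\Q$, let $a_j(x)$ be the exponent of $\ell_j$ in the denominator of
$x$. The register represents the counters $(c_1,c_2)$ when
\[
 a_1=c_1+1,\qquad a_2=c_2+1,\qquad a_0=c_1+c_2+1 .
\]
Let $D$ be the integer, prime to $29M$, given by Lemma~\ref{dense} of the
appendix. Let $\delta=1/(5^eD)$, where $e$ is a large integer. The states of the
machine become states of the first kind, and the program is built as follows.

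\begin{enumerate}
\item Replace each transition on the counter $c_j$ by a sequence of edges
through new states. The sequence begins with
 \begin{itemize}
 \item the edge $y=x/(\ell_0\ell_j)$, for an increment;
 \item the edge $y=\ell_0\ell_jx$, for a decrement;
 \item the edges $y=\ell_jx$ and $y=x/\ell_j^2$, for a zero test.
 \end{itemize}
It ends with an edge (b) and an edge (c), whose constants satisfy
$A,A'\in29\,\Z[1/5]$ and $B,B'\in\Z[1/5]$.
\item Add an edge $y=Mx$ from the halting state to a new state $q_f$.
\item Add to every state the ten loops $y=5x+k\delta$ and $y=(x+k\delta)/5$,
where $k\in\{-2,\dots,2\}$.
\end{enumerate}
The input $n$ is represented by $x_n=\delta/\big(M(\ell_0\ell_1)^n\big)$. Note
that the scheme does not depend on $\delta,A,B,A',B'$.

\subsubsection{From a Run to a Computation}
Edges (b) and (c) extract square roots, so the register could become irrational.
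The factor $29$ ensures that it would never be rational again.

\begin{lemma}\label{rational}
All the values of a run from $(q_0,x_n)$ to $(q_f,0)$ are rational.
\end{lemma}

\begin{proof}
The values are algebraic. Extend the $29$-adic valuation to the field of
algebraic numbers, and write $X\equiv0$ if $X$ has positive valuation. Fix the
walk of the run, and consider any sequence of algebraic numbers which starts
with $x_n$, ends with $0$, and satisfies the equations of the edges.

All terms of such a sequence have nonnegative valuation, by induction. This is
clear for edges (a). For the other edges, the equation
\begin{equation}\label{conic}
 X^2-\frac65XY+\frac{34}{25}Y^2=\frac1M
\end{equation}
of $\cC$ has unit coefficients, so each coordinate is integral if the other one
is. Moreover $X\equiv0$ on an edge (b), and $Y\equiv0$ on an edge (c).

Two such sequences are equal, by induction from the end. Edges (a) are
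injective. On an edge (b), the new value determines $Y$. If the two sequences
used different roots $X$ of (\ref{conic}), the sum $6Y/5$ of these roots would
be $\equiv0$. Then (\ref{conic}) would give $1/M\equiv0$, which is false. Edges
(c) are symmetric.

Every Galois conjugate of the run is such a sequence. So it equals the run, and
the values are rational.
\end{proof}

\begin{lemma}\label{sound}
If there is a run from $(q_0,x_n)$ to $(q_f,0)$, then the machine accepts $n$,
in no more steps than the run has edges.
\end{lemma}

\begin{proof}
By Lemma~\ref{rational}, the exponents $a_j$ are defined throughout the run. The
loops preserve them. By Lemma~\ref{local} of the appendix, edges (b) and (c)
also preserve them, and can be used only if $a_0,a_1,a_2\ge1$. Hence these
inequalities hold at all states of the machine.

It follows that an increment raises $a_0$ and $a_j$ by one. A decrement lowers
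both by one, and it cannot be completed if $a_j=1$. A zero test changes only
$a_j$. If $a_j\ge2$, it replaces $a_j$ by $a_j+1$. If $a_j=1$, its first edge
gives $a_j=0$, its second edge gives $a_j\le2$, and so it ends with
$a_j\in\{1,2\}$.

Thus $\Delta=a_1+a_2-a_0-1$ never decreases from one state of the machine to the
next. A zero test increases it unless $a_j=1$ both before and after. Initially
$\Delta=0$. The final value $0$ has $a_0=a_1=a_2=0$, so before the edge $y=Mx$
all three exponents were $1$, and again $\Delta=0$. Therefore no zero test has
increased $\Delta$, and the pairs $(a_1-1,a_2-1)$ form an accepting computation.
\end{proof}

\subsubsection{From a Computation to a Run}

\begin{lemma}\label{complete}
For every $\varepsilon>0$, the constants $\delta,A,B,A',B'$ can be chosen so
that the offsets and all $x_n$ lie in $(-\varepsilon,\varepsilon)$, and so that
for every accepted $n$ there is a run from $(q_0,x_n)$ to $(q_f,0)$ with all its
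values in $(-\varepsilon,\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\cA=D^{-1}\Z[1/(5M)]$ and $I=[-\delta/2,\delta/2)$. All values will lie in
$\cA$. Write $x\sim x'$ if the denominator of $x-x'$ is prime to $M$.

The loop $y=x/5$ brings any value into $I$ without changing the exponents $a_j$,
and we do this on arrival at each state. The loops also lead, within $I$, from
any $x\in\cA\cap I$ to any $x'\in\cA\cap I$ with $x\sim x'$. Indeed,
$x-x'\in\delta\,\Z[1/5]$. The loops $y=5x+k\delta$ perform multiplication by $5$
on $\R/\delta\Z$, with representatives in $I$. After enough steps $x$ and $x'$
have the same image, and the other five loops lead back from it to $x'$.

Now follow an accepting computation. The first edge of an increment or a
decrement changes the exponents as required. In a zero test, the first edge
gives a value $x$ with $a_j(x)=0$. Since $\ell_j^2\,\Z[1/5]$ is dense in $\R$,
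there is an $x'\in(x+\Z[1/5])\cap I$ congruent to $\ell_j$ modulo $\ell_j^2$. We
move to $x'$, and the second edge restores $a_j=1$.

Consider an edge (b), and a value $x\in\cA\cap I$ with all $a_j(x)\ge1$. If $A$
is close to $X_0$, then $\cC$ has a point $(A,Y_A)$ close to $(X_0,Y_0)$. By
Lemma~\ref{dense}, there are points $(X,Y)\in\cC$ arbitrarily close to $(A,Y_A)$
with $X\in29\cA$, $Y\in\cA$ and $X\sim29x$. For such a point, $x'=(X-A)/29$ lies
in $\cA\cap I$ and $x'\sim x$. We move to $x'$ and take the edge. The new value
$5Y-B\in\cA$ has the same exponents, and it is as close as we wish to $5Y_A-B$.
Edges (c) are symmetric.

At the end, the edge $y=Mx$ gives a value $y\sim0$, and the loops lead to $0$.
It remains to take $\delta<\varepsilon/M$, and to take $A,B,A',B'$ close enough
to $X_0,5Y_0,Y_0,5X_0$. This is possible because $29\,\Z[1/5]$ is dense in $\R$.
\end{proof}

Take the number $\varepsilon$ which Lemma~\ref{space} provides for our scheme,
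then the constants of Lemma~\ref{complete}, and then the workspace $W$ of the
resulting program. None of them depends on $n$. By Lemmas~\ref{space},
\ref{sound} and~\ref{complete}, $W$ contains a path from $[q_0,x_n]$ to
$[q_f,0]$ if and only if the machine accepts $n$. We have proved our main
result.

\begin{theorem}\label{main}
There are a workspace $W\subset\R^3$, a rational placement $\mathbf t$, and a
computable sequence of rational placements $\mathbf s_n$, such that it is
undecidable, given $n$, whether $W$ contains a path of curvature at most one
from $\mathbf s_n$ to $\mathbf t$.
\end{theorem}

A path of length $d$ yields an accepting computation with at most $d$ steps. A
computable bound on $d$ would therefore make acceptance decidable.

\begin{corollary}
In this fixed bounded workspace, no computable function of $n$ bounds the length
needed to go from $\mathbf s_n$ to $\mathbf t$ for all $n$ for which this is
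possible.
\end{corollary}

\section{The Case of Tours}
Let $Z$ be a vertical rational line which does not meet the workspace $W$. A
{\em tour} of $Z$ in $W$ is a closed path in $W$, with equal initial and final
tangents, whose winding number around $Z$ is not zero. This is a version in
space, without convexity, of the tours of \cite{BCDRY}.

\begin{theorem}
It is undecidable, given $W$ and $Z$, whether there is a tour of $Z$ in $W$ with
curvature at most one.
\end{theorem}

\begin{proof}
Add to the program a {\em return edge} $y=5x+x_n$ from $q_f$ to $q_0$. The
scheme still does not depend on $n$. When laying out its network, leave one of
the connecting chains of the return edge for the end. Choose $Z$ far from
everything else, and let this last chain go once around $Z$, as
Lemma~\ref{route} allows.

Choose the constants and build the workspace as before, with one change. At the
joint $o$ which ends the first wire of the return edge, add to (\ref{wall}) the
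condition $|\langle\nu',w-o\rangle|\le|z|$, where $\nu'$ is a rational vector
along $L$ with $0<|\nu'|<1$. The mid-plane can now be crossed there only at $o$,
and the quarter circles from $o$ are not obstructed. So the return edge can be
used with the value $x=0$, and with no other. The resulting workspace $W_n$ is
computable from $n$, since only the translation of one multiplier depends on
$n$.

If $n$ is accepted, the path from $[q_0,x_n]$ to $[q_f,0]$ and the return edge
form a tour. Conversely, the proof of Lemma~\ref{space} applies to a closed path
in $W_n$. After a possible reversal, all its pieces follow their hops forward,
and they give a closed run. If the winding number is not zero, this run uses the
return edge. From one use to the next, going around the closed run, it leads
from $(q_0,x_n)$ to $(q_f,0)$ in the original program. By Lemma~\ref{sound}, $n$
is accepted.
\end{proof}

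\section{Conclusions}
A bound on the curvature makes the motion planning problem for a single point
among polyhedra undecidable. By the theorem of Fortune and Wilfong \cite{FW},
three is the smallest dimension in which this happens. Exact algorithms in space
must therefore restrict the workspace or the class of paths.

Our construction uses exact contacts. It does not settle the case of workspaces
bounded by disjoint embedded surfaces, nor the case of paths which may not touch
the obstacles. It would also be interesting to know whether reachability is
decidable inside a convex polytope.

\appendix
\section{Technical Lemmas}
This appendix contains the general position argument used for the wires and two
arithmetic facts about the ellipse $\cC$.

\begin{lemma}\label{route}
Consider finitely many hops, and let $F$ be the set of the projections on the
mid-plane of the centers of their horizontal arcs of positive length. Let
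$p\ne p^*$ be points outside $F$, each an endpoint of exactly one of the hops,
and let $Q$ be an open quadrant. There is a simple chain of semicircles from $p$
to $p^*$, alternately upper with heading in $Q$ and lower with heading in $-Q$,
which meets the given hops only at $p$ and $p^*$, and there from the opposite
side of the mid-plane. The chain can be made to follow any given plane curve
from $p$ to $p^*$ within a constant distance.
\end{lemma}

\begin{proof}
Two consecutive semicircles have displacement $2(v-v')$ with $v,v'\in Q$. For
$v\ne v'$ these vectors form an open set symmetric about the origin. So the
displacements of four consecutive semicircles cover a disc around the origin.
Using one more semicircle if the prescribed sides require it, we get a chain
from $p$ to $p^*$ along the given curve. We take it with at least six
semicircles. Two nonparallel semicircles can compensate any small change in the
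others, so we may assume that no two are parallel.

The vector between two joints of the chain, other than $p^*-p$, can be varied:
change one heading, either between these joints or outside them, and compensate
with two semicircles of the other part. So we may assume that the inner joints
are distinct and avoid $F$ and all given endpoints. Consecutive hops then meet
only at their common joint.

Let $H$ be a semicircle of the chain, and let $H'$ be a hop, given or in the
chain, which has no joint in common with $H$. Removing them cuts the chain into
at most three stretches, one of which has two semicircles or more. This stretch
is adjacent to a removed semicircle, say $H$. By compensating in the stretch, we
can rotate $H$ about its other endpoint $o$ while $H'$ stays fixed. Then $H$
runs through halves of meridians of the torus $(|w-o|-1)^2+z^2=1$, and these are
disjoint except at $o$.

A circle either lies on this torus or meets it in finitely many points. The
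horizontal arc of $H'$ does not lie on it, since $o\notin F$. If one of the
vertical circles of $H'$ lies on it, then its two points in the mid-plane are at
distance $0$ or $2$ from $o$, and their midpoint is at distance $1$. By the
parallelogram law one of them is $o$, so the circle is a single meridian. In all
cases only finitely many positions of $H$ meet $H'$, and an arbitrarily small
rotation separates them. Disjointness survives small changes, so we can treat
the pairs $H,H'$ one after the other.
\end{proof}

Below, $\Q_\ell$ is the field of $\ell$-adic numbers, $\Z_\ell$ its ring of
integers, and $\ord$ its valuation. For $\ell\equiv1\pmod4$ we fix
$\iota\in\Z_\ell$ with $\iota^2=-1$.

\begin{lemma}\label{local}
Let $\ell$ be a prime factor of $M$. Every point of $\cC$ over $\Q_\ell$ has
$\ord X=\ord Y\le-1$. Every element of $\Q_\ell$ of negative valuation is the
coordinate $X$ of some such point, and the coordinate $Y$ of some such point.
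\end{lemma}

\begin{proof}
In the coordinates $\omega_\pm=X-\frac35Y\pm\iota Y$, the equation is
$\omega_+\omega_-=1/M$. The valuations of $\omega_+$ and $\omega_-$ have sum
$-1$, so they differ, and the smaller one is negative. Both $X$ and $Y$ have the
form $\beta_+\omega_++\beta_-\omega_-$ with $\beta_\pm\in\Z_\ell$, where
$\beta_+\beta_-$ is $17/50$ and $1/4$ respectively. Thus the $\beta_\pm$ are
units, which proves the first claim. To give this coordinate a value $x$ with
$\ord x\le-1$, we have to solve a quadratic equation with discriminant
$x^2\big(1-4\beta_+\beta_-/(Mx^2)\big)$. The second factor is $1$ modulo $\ell$,
so the discriminant is a square by Hensel's lemma.
\end{proof}

\begin{lemma}\label{dense}
There is a positive integer $D$, prime to $29M$, with the following property.
Let $\cA=D^{-1}\Z[1/(5M)]$, and let $x$ be a rational number whose denominator
is divisible by $M$. Then the points $(X,Y)\in\cC$ such that $X\in29\cA$,
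$Y\in\cA$, and the denominator of $X-x$ is prime to $M$, are dense in the real
ellipse. The same holds with $X$ and $Y$ exchanged.
\end{lemma}

\begin{proof}
For a ring $R$, let $\T(R)$ be the group of the expressions $a+ib$ with
$a,b\in R$ and $a^2+b^2=1$. For each of the four primes $\ell$ dividing $29M$,
the map $a+ib\mapsto a+\iota b$ identifies $\T(\Q_\ell)$ with $\Q_\ell^*$ and
$\T(\Z_\ell)$ with $\Z_\ell^*$. In the coordinate $X-\frac35Y+iY$, the ellipse
is $\zeta\,\T$, where $1/\zeta$ is a Gaussian integer of norm $M$. Put
\[
 H=\T(\R)\times\T(\Z_{29})\times\prod_{\ell\mid M}\T(\Q_\ell).
\]
Let $\Lambda\subset\T(\Z[1/(5M)])$ be generated by $\gamma=(3+4i)/5$ and by the
three numbers $\pi_\ell/\bar\pi_\ell$, where $\pi_\ell$ is a Gaussian prime
above $\ell\mid M$.

The closure of $\Lambda$ in $H$ is open and has finite index. To see this, take
a power $\gamma^k$, $k>0$, which is $1$ modulo each of the four primes. It is
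not a root of unity, so its powers are dense in an open pro-$\ell$ subgroup of
each $\Z_\ell^*$. By the Chinese remainder theorem they are dense in the product
$V$ of these subgroups. The exponents which lead into a given nonempty open
subset of $V$ contain an arithmetic progression, along which the powers are
dense in $\T(\R)$. So the closure contains $\T(\R)\times V$. Finally,
$\pi_\ell/\bar\pi_\ell$ has valuation $\pm1$ at $\ell$ and is a unit at the
other primes, which makes the index finite.

The circle has a rational parametrization, and $\Q$ is dense in the product of
$\R$ and finitely many distinct fields $\Q_\ell$ (weak approximation). Hence the
rational points of $H$ are dense in $H$. Choose one in each coset of the closure
of $\Lambda$, and call this finite set $E$. Then $E\Lambda$ is dense in $H$. Let
$D$ be the least common denominator of $E$, with the prime factors of $M$
removed. It is prime to $29$, and the points of $\zeta E\Lambda$ have
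$X,Y\in\cA$.

It remains to check that the required conditions define a nonempty open subset
of $\zeta H$. In the real factor we take any open arc. At $\ell\mid M$ we ask
for $X-x\in\Z_\ell$, which is possible by Lemma~\ref{local}. At $29$ we ask for
$X\in29\,\Z_{29}$. Modulo $29$ we have $M\equiv9^2$ and $34\equiv11^2$, so
(\ref{conic}) has a solution over $\Z_{29}$ with $X=0$. It also has one with
$Y=0$, which gives the statement with the coordinates exchanged.
\end{proof}

\end{document}
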